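\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\Bohr}{\operatorname{Bohr}}

\title{Large sum-avoiding subsets:\\ Beyond every power of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A subset $S$ of a set $A$ of integers is sum-avoiding if no two distinct elements of $S$ add up to an element of $A$. Erd\H{o}s and Moser asked how large a sum-avoiding subset can be guaranteed in a set of $n$ integers. We show that there is always one of size at least $(\log n)^{c\log\log n}$. This improves the bounds of the form $(\log n)^{1+c}$ due to Sanders and Beker, and answers the question, from Green's list of open problems, of whether size $(\log n)^{100}$ can be achieved. The proof runs a greedy argument on translates of Bohr sets and applies it recursively.
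\end{abstract}

\section{Introduction}

For a finite set $A$ of integers, a subset $S\subseteq A$ is \emph{sum-avoiding} in $A$ if $s+s'\notin A$ for all distinct $s,s'\in S$. Let $\phi(n)$ be the largest integer such that every set of $n$ integers has a sum-avoiding subset of size $\phi(n)$. Estimating $\phi(n)$ is a classical problem of Erd\H{o}s and Moser \cite{Erd}. A greedy argument gives $\phi(n)=\Omega(\log n)$, as shown by Klarner and by Choi \cite{Choi}. In the other direction, Choi proved that $\phi(n)\le n^{2/5+o(1)}$, and Ruzsa \cite{Ruz} used a Behrend-type construction to show that $\phi(n)\le \exp(O(\sqrt{\log n}))$.

Improving the logarithmic lower bound has proved difficult. Sudakov, Szemer\'edi and Vu \cite{SSV} were the first to show that $\phi(n)/\log n\to\infty$, and better rates of growth were found by Dousse \cite{Dou} and Shao \cite{Shao}. Sanders \cite{San21} then proved that $\phi(n)\ge(\log n)^{1+c}$ for some $c>0$ and all large $n$. The best previous bound we are aware of is due to Beker \cite{Bek}, who used the methods of Kelley and Meka \cite{KM} to show that any $c<1/68$ is allowed. Problem 2 in Green's list of open problems \cite{Gr} asks whether $\phi(n)\ge(\log n)^{100}$ for large $n$.

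\vspace{0.2cm}
\noindent{\bf A lower bound beyond every power of the logarithm.} Our main result answers this question affirmatively.

\begin{restatable}{thm}{mainthm}\label{thm:main}
There exists $c>0$ such that, for all sufficiently large $n$, every set $A$ of $n$ integers has a sum-avoiding subset $S$ with
\[
|S|\ge(\log n)^{c\log\log n}.
\]
\end{restatable}

The same bound follows in every torsion-free abelian group, since the group generated by $A$ has a homomorphism to $\Z$ which is injective on $A\cup(A+A)$. Theorem \ref{thm:main} does not determine the order of growth of $\phi(n)$, and we discuss the remaining gap in Section \ref{sec:conclusion}.

\vspace{0.2cm}
\noindent{\bf Heights and midpoints.} The earlier superlogarithmic bounds come from finding many points in a dense set whose pairwise midpoints also lie in that set. In a random subset of $\Z_p$ of density $1/2$, such configurations have only $O(\log p)$ points \cite{G05}, so we look for a different structure. It is suggested by Ruzsa's construction, which consists of layers at the scales $1,2,4,\dots$. After rescaling the layers, a sum of two elements of one layer becomes their midpoint in the next. We record the last layer containing a point as its height.

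Let $p$ be an odd prime and let $h:\Z_p\to\Z$ be a function. We call $X\subseteq\Z_p$ \emph{flat} if
\[
h\left(\frac{x+y}{2}\right)\le h(x)\qquad\text{for all $x,y\in X$ with $h(x)=h(y)$.}
\]
We deduce Theorem \ref{thm:main} from the following result.

\begin{restatable}{thm}{flatthm}\label{thm:flat}
There exists $c>0$ such that the following holds for all sufficiently large primes $p$. Let $h:\Z_p\to\Z$, and suppose that the set $\{x:h(x)\ge0\}$ has size at least $\exp(-(\log p)^c)p$. Then this set has a flat subset of size at least $(\log p)^{c\log\log p}$.
\end{restatable}

\vspace{0.2cm}
\noindent{\bf The greedy procedure.} Our procedure resembles an argument of Fox, Luo, Pham and Zhou \cite{FLPZ}. To obtain a large sumset from a few translates of a set, they add translates one at a time, for as long as some translate lies substantially outside the union of the earlier ones. A long run gives what they want. An early stop shows that the few chosen translates nearly contain all the others, and a count of short walks in a sum graph turns this into additive structure.

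We use a dichotomy of this kind for translates of Bohr sets, which we call cells. Write $H_t=\{x:h(x)\ge t\}$, and let $r$ be a small power of $\log p$. We prove by induction on $m$ that if $H_s$ is dense on a cell, then it has a flat subset of size $r^m$ avoiding any prescribed very sparse set. For the inductive step, choose $t$ so that $H_{t+1}$ is sparse but $H_t$ is not too sparse. We greedily select cells on which $H_t$ is dense, in such a way that almost all midpoints between different cells lie outside $H_{t+1}$. If we find $r$ cells, then we can combine flat sets obtained from each of them.

If the procedure stops early, then the points excluded by the few chosen cells form a sparse and structured set, and outside this set we find a cell on which $H_t$ is negligible. We take one flat set of size $r^{m-1}$ in $H_t$, move to the new cell, and start again at a lower height. After $r$ early stops we have $r$ flat sets in disjoint ranges of heights, and their union is again flat. Both outcomes therefore gain a factor of $r$. The ranks of the Bohr sets grow only additively, which allows us to use the same $r$ at $\Omega(\log r)$ levels of the induction.

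To find each new cell, we count walks of length two in a sum graph, and then use the sifting argument of Kelley and Meka \cite{KM} together with almost-periodicity \cite{CS,SS}.

\vspace{0.2cm}
\noindent\textbf{Organization of the paper.} In Section \ref{sec:cells}, we show how to find a dense cell for a set which contains many of its own midpoints. In Section \ref{sec:greedy}, we run the greedy procedure and prove Theorem \ref{thm:flat}. In Section \ref{sec:integers}, we deduce Theorem \ref{thm:main}.

\vspace{0.2cm}
\noindent\textbf{Notations and conventions.} Logarithms are natural unless a base is shown, and the constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We write $2\cdot B=\{2b:b\in B\}$, while $2A-2A$ denotes $A+A-A-A$. Random elements of finite sets are uniform and independent. For a nonempty finite set $U$, we write $\mu_U(S)=|S\cap U|/|U|$ for the density of $S$ on $U$. In Sections \ref{sec:cells} and \ref{sec:greedy}, $p$ is a sufficiently large prime and
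\[
r=\lfloor(\log p)^{1/40}\rfloor,\qquad \eta=e^{-r^2}.
\]

\section{Dense cells from many midpoints}\label{sec:cells}

In this section, we prove Lemma \ref{lem:dense}, which supplies the cells for the greedy procedure.

\subsection{Bohr sets and cells}

For a nonempty set $\Gamma\subseteq\Z_p$ and $\rho>0$, the Bohr set of rank $d=|\Gamma|$ and radius $\rho$ is
\[
B=\Bohr(\Gamma,\rho)=\{x\in\Z_p:|e^{2\pi i\gamma x/p}-1|\le\rho\text{ for all }\gamma\in\Gamma\}.
\]
We regard $\Gamma$ and $\rho$ as part of the data of $B$, and put $B^{(\tau)}=\Bohr(\Gamma,\tau\rho)$. Following Bourgain \cite{Bou}, we call $B$ \emph{regular} if
\[
(1-100d|\tau|)|B|\le|B^{(1+\tau)}|\le(1+100d|\tau|)|B|\qquad\text{whenever }|\tau|\le 1/(100d).
\]
We use two standard facts (see \cite{BlS,TV}): $|B|\ge(\rho/2\pi)^dp$ when $\rho\le2$, and $B^{(\tau)}$ is regular for some $\tau\in[1/2,1]$.

The \emph{complexity} of $B$ is $\cx(B)=\max(d,\log(1/\rho))$. If $B$ is regular, then $2\cdot B=\Bohr(\{\gamma/2:\gamma\in\Gamma\},\rho)$ is regular and has the same complexity. A \emph{cell} is a translate $U=x+B_U$ of a regular Bohr set $B_U$, and we put $\cx(U)=\cx(B_U)$. Every Bohr set below has complexity at most $r^{16}$, so every cell satisfies
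\begin{equation}\label{eq:size}
|U|\ge p\exp(-2r^{32})\ge\sqrt p.
\end{equation}

For each regular Bohr set $B$, fix a regular Bohr set $B^-=B^{(\tau)}$ with $\tau\in[\eta^2/2,\eta^2]$. Then $\cx(B^-)\le\cx(B)+3r^2$. A \emph{small shift} for $B$, or for any translate of $B$, is a sum of at most four elements of $B^-$. Small shifts lie in $B^{(4\tau)}\subseteq B$, so regularity gives
\begin{equation}\label{eq:growth}
|B+B^-+B^-+B^-+B^-|\le(1+\eta)|B|.
\end{equation}
Consequently, if $w$ is a small shift for a cell $U$ and $f:\Z_p\to[0,1]$, then
\begin{equation}\label{eq:shift}
\left|\E_{x\in U}f(x+w)-\E_{x\in U}f(x)\right|\le\eta.
\end{equation}

We will need the following case of a theorem of Schoen and Sisask, which builds on work of Croot and Sisask \cite{CS} and Sanders \cite{San12}. It is stated in \cite{SS} for regular Bohr sets, but regularity can be imposed on either Bohr set at the cost of halving its radius.

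\begin{thm}[\cite{SS}, Theorem 5.4]\label{thm:ap}
There exists $C>0$ such that the following holds. Let $K\ge2$, and let $B\subseteq\Z_p$ be a Bohr set of rank $d$ and radius $\rho\le2$. Let $A_1,A_2,S\subseteq\Z_p$ be nonempty, with $|A_2+B|\le K|A_2|$ and $|A_1|\le|S|\le K|A_1|$. Put
\[
f(x)=\PP_{a_1\in A_1,\,a_2\in A_2}[x+a_1-a_2\in S].
\]
Then there is a regular Bohr set $B'\subseteq B$, of rank at most $d+C(\log K)^4$ and radius at least $\rho/(dK)^C$, such that $|f(x+w)-f(x)|\le1/8$ for all $x\in\Z_p$ and $w\in B'$.
\end{thm}

\subsection{A mean square increment}

The next lemma is a version of the sifting and almost-periodicity steps of Kelley and Meka \cite{KM}, in the Bohr set setting of Bloom and Sisask \cite{BlS}. We include a proof since we need the conclusion in mean square.

\begin{lem}\label{lem:sift}
Let $B_1$ be a regular Bohr set with $\cx(B_1)\le2r^{15}$, and let $B_2=B_1^-$. Let $A\subseteq B_1$ and $Y\subseteq B_2$ with $|Y|\ge e^{-4r}|B_2|$, and put $F(z)=|A\cap(A+z)|/|B_1|$. Suppose that
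\[
\E_{y,y'\in Y}F(y-y')\ge\sigma\ge e^{-4r}.
\]
Then there is a regular Bohr set $B'\subseteq B_2$ with $\cx(B')\le\cx(B_1)+r^9$ such that
\[
\E_{z\in B_1}\,\mu_{z+B'}(A)^2\ge\sigma/10.
\]
\end{lem}

\begin{proof}
Let $B_3=B_2^-$ and $B_4=B_3^-$. Fix $y'\in Y$ with $\E_{y\in Y}F(y-y')\ge\sigma$. Since $F\le1$, we have $F(y-y')\ge\sigma/2$ for at least $\sigma|Y|/2\ge e^{-8r}|B_2|/2$ elements $y\in B_2$. Put $C_1=B_2$ and $C_2=y'+B_3$. By \eqref{eq:shift},
\[
\PP_{x_1\in C_1,\,x_2\in C_2}[F(x_1-x_2)\ge\sigma/2]\ge e^{-8r}/2-\eta\ge e^{-9r}.
\]

Let $D=B_1+B_2+B_2$ and $\lambda=|B_1|/|D|\in[1/2,1]$. Choose $q=20r$ random elements $s_1,\dots,s_q$ of $D$, and for $i=1,2$ set
\[
A_i=\{x\in C_i:x+s_1,\dots,x+s_q\in A\}.
\]
For every $x\in C_1\cup C_2$ we have $A-x\subseteq D$. Hence a pair $(x_1,x_2)\in C_1\times C_2$ lies in $A_1\times A_2$ with probability $(\lambda F(x_1-x_2))^q$. Let $S=\{z\in C_1-C_2:F(z)\ge\sigma/4\}$, and let $N$ be the number of pairs $(a_1,a_2)\in A_1\times A_2$ with $a_1-a_2\notin S$. Then
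\[
\frac{\E\left[|A_1||A_2|-4N\right]}{|C_1||C_2|}\ge e^{-9r}(\lambda\sigma/2)^q-4(\lambda\sigma/4)^q\ge e^{-100r^2}.
\]
We can therefore fix $A_1,A_2$ such that $|A_i|\ge e^{-100r^2}|C_i|$ for $i=1,2$, and $a_1-a_2\in S$ for at least three quarters of the pairs $(a_1,a_2)\in A_1\times A_2$. If $|A_1|>|S|$, we keep only the $|S|$ elements of $A_1$ which lie in the most such pairs. This does not decrease the proportion of such pairs.

By \eqref{eq:growth}, $|S|\le2|C_1|$ and $|A_2+B_4|\le2|C_2|$. Thus Theorem \ref{thm:ap} applies to $B_4$ with $K=2e^{100r^2}$. It gives a regular Bohr set $B'\subseteq B_4$ with $\cx(B')\le\cx(B_1)+O(r^8)$ such that $f(w-w')\ge f(0)-1/4\ge1/2$ for all $w,w'\in B'$. By the definition of $S$,
\[
\E_{a_1\in A_1,\,a_2\in A_2}\,\E_{w,w'\in B'}F(w-w'+a_1-a_2)\ge\sigma/8.
\]
Let $g(z)=\mu_{z+B'}(A)$. For every $v\in\Z_p$, the Cauchy--Schwarz inequality gives
\[
\E_{w,w'\in B'}F(w-w'+v)=\frac1{|B_1|}\sum_zg(z)g(z-v)\le\frac1{|B_1|}\sum_zg(z)^2.
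\]
Hence $\sum_zg(z)^2\ge\sigma|B_1|/8$. Finally, $g\le1$ and $g$ vanishes outside $B_1+B_2$, so \eqref{eq:growth} yields $\E_{z\in B_1}g(z)^2\ge\sigma/8-\eta\ge\sigma/10$.
\end{proof}

\subsection{Finding a dense cell}

We call a set $H\subseteq\Z_p$ \emph{$k$-convex} if, for every $Y\subseteq H$, at least $|Y|^2/k$ of the pairs $(y,y')\in Y\times Y$ satisfy $(y+y')/2\in H$. Two features of the next lemma are important for us. The density of $H$ on the new cell does not depend on its initial density, and the density of a given exceptional set grows by only a polynomial factor.

\begin{lem}\label{lem:dense}
Let $r\le k\le e^r$ and $\beta,\epsilon\in[e^{-r},1]$. Let $H\subseteq\Z_p$ be $k$-convex, let $E\subseteq\Z_p$, and let $U$ be a cell with $\cx(U)\le r^{15}$, $\mu_U(H)\ge\beta$ and $\mu_U(E)\le\epsilon$. Then there is a cell $V$ with $B_V\subseteq B_U$ and $\cx(V)\le\cx(U)+r^{11}$ such that
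\[
\mu_V(H)\ge k^{-7}\qquad\text{and}\qquad\mu_V(E)\le k^8\beta^{-9}\epsilon.
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} We first pass to a cell on which no large density increment is available. We maintain a cell $W$, initially $U$, such that
\[
\gamma:=\mu_W(H)\ge\beta\qquad\text{and}\qquad\mu_W(E)\le\xi:=(\gamma/\beta)^9\epsilon.
\]
Call a cell $W'$ \emph{admissible} if $B_{W'}\subseteq B_W$ and $\cx(W')\le\cx(W)+2r^9$. If some admissible $W'$ satisfies $\mu_{W'}(H)\ge k\gamma$ and $\mu_{W'}(E)\le(\mu_{W'}(H)/\gamma)^9\xi$, we replace $W$ by $W'$. This preserves the two conditions, and it can happen at most $r$ times since $\beta\ge e^{-r}$.

When the process ends, every admissible $W'$ satisfies $(\mu_{W'}(H)/\gamma)^9\le k^9+\mu_{W'}(E)/\xi$. Hence, for an admissible cell $W'$ drawn from any probability distribution,
\begin{equation}\label{eq:moment}
\E\,\mu_{W'}(E)\le k^9\xi\qquad\text{implies}\qquad\left(\E\,\mu_{W'}(H)^9\right)^{1/9}\le2k\gamma.
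\end{equation}
Since $\xi\le\beta^{-9}\epsilon$ and $2r^9(r+1)\le r^{11}$, it suffices to find an admissible cell $V$ with $\mu_V(H)\ge k^{-7}$ and $\mu_V(E)\le k^8\xi$.

\vspace{0.1cm}
\noindent\textbf{Step 2.} We now choose $V$. Let $B_0=B_W^-$, $B_1=B_0^-$ and $B_2=B_1^-$. For random $x\in W$ and $u_1,u_2\in B_0$, consider the admissible cells
\[
W_1=x+2u_1+2\cdot B_1,\qquad W_2=x+2u_2+2\cdot B_2,\qquad V=x+u_1+u_2+B_1.
\]
By \eqref{eq:shift}, the expected density of $E$ on each of them is at most $\xi+\eta\le2\xi$. Let $T$ be the proportion of pairs $(y_1,y_2)\in W_1\times W_2$ for which $y_1$, $y_2$ and $(y_1+y_2)/2$ all lie in $H$. Apply \eqref{eq:shift} to the averages over $u_1$ and $u_2$, and then apply $k$-convexity to the sets $H\cap(x+2\cdot B_0)$. This gives
\begin{align*}
\E\,T&\ge\PP[x+2u_1,\ x+2u_2,\ x+u_1+u_2\in H]-2\eta\\
&\ge\frac1k\,\E_{x\in W}\,\mu_{x+2\cd B_0}(H)^2-2\eta\ge\frac{(\gamma-\eta)^2}{k}-2\eta\ge\frac{\gamma^2}{2k}.
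\end{align*}

The event that $E$ has density more than $k^8\xi$ on one of $W_1,W_2,V$ has probability at most $6k^{-8}$. We have $T\le\mu_{W_1}(H)\mu_{W_2}(H)$. By \eqref{eq:moment} and H\"older's inequality with exponents $4,4,2$, this event contributes at most $(2k\gamma)^2(6k^{-8})^{1/2}\le\gamma^2/(4k)$ to $\E\,T$. We can thus fix $x,u_1,u_2$ such that $T\ge\gamma^2/(4k)$ and $E$ has density at most $k^8\xi$ on all three cells. Applying \eqref{eq:moment} to the fixed cell $W_2$, we also have $\mu_{W_2}(H)\le2k\gamma$.

\vspace{0.1cm}
\noindent\textbf{Step 3.} Suppose for a contradiction that $\mu_V(H)<k^{-7}$. Define
\begin{gather*}
A=\{a\in B_1:x+2u_1+2a\in H\},\qquad Y=\{y\in B_2:x+2u_2+2y\in H\},\\
Z=\{z\in B_1+B_2:x+u_1+u_2+z\in H\}.
\end{gather*}
Then $|Z|\le2k^{-7}|B_1|$ by \eqref{eq:growth}, and $e^{-4r}\le T\le|Y|/|B_2|\le2k\gamma$. Join $y\in Y$ to $z\in Z$ if $z-y\in A$. This bipartite graph has $T|B_1||B_2|$ edges, so it has at least $(T|B_1||B_2|)^2/|Z|$ walks of length two starting in $Y$. At most $|A\cap(A+y-y')|$ of them go from $y$ to $y'$. Therefore
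\[
\E_{y,y'\in Y}\frac{|A\cap(A+y-y')|}{|B_1|}\ge T^2\cdot\frac{|B_2|^2}{|Y|^2}\cdot\frac{|B_1|}{|Z|}\ge\frac{k^3\gamma^2}{128}.
\]

Let $B'$ be given by Lemma \ref{lem:sift} with $\sigma=k^3\gamma^2/128$. For random $z\in B_1$, the cell $W'=x+2u_1+2z+2\cdot B'$ is admissible and satisfies $\mu_{W'}(H)\ge\mu_{z+B'}(A)$. Hence $\E\,\mu_{W'}(H)^2\ge k^3\gamma^2/1280$. On the other hand, \eqref{eq:shift} gives $\E\,\mu_{W'}(E)\le\mu_{W_1}(E)+\eta\le k^9\xi$, so \eqref{eq:moment} shows that $\E\,\mu_{W'}(H)^2\le4k^2\gamma^2$. As $k\ge r$ is large, this is a contradiction.
\end{proof}

\section{Large flat sets from a greedy procedure}\label{sec:greedy}

This section contains the proof of Theorem \ref{thm:flat}, which we state again.

\flatthm*

Put $H_t=\{x:h(x)\ge t\}$, and fix the parameters
\[
M=\left\lfloor\frac{\log r}{10}\right\rfloor,\qquad k=r^M,\qquad\epsilon_m=k^{-1000^{m+1}}\quad(0\le m\le M).
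\]
Then $r\le k\le e^r$ and $\log k=\Omega((\log\log p)^2)$. Since $1000^M\le r^{0.7}$, we also have $\epsilon_m\ge e^{-r}$ for all $m\le M$.

For the rest of the section, we assume for a contradiction that $H_0$ has no flat subset of size $k$. Then \emph{$H_t$ is $k$-convex for every $t\ge0$}. Indeed, given $Y\subseteq H_t$, join $y,y'\in Y$ if $h(y)=h(y')<h((y+y')/2)$. Independent sets in this graph are flat, so by Tur\'an's theorem at least $|Y|^2/k$ ordered pairs are equal or adjacent. The midpoint of each such pair lies in $H_t$.

The following statement is suited to induction because the flat set is required to avoid an arbitrary sparse set.

\begin{prop}\label{prop:induction}
Let $0\le m\le M$ and $s\ge0$ be integers, and let $E\subseteq\Z_p$. Suppose that there is a cell $U$ with
\[
\cx(U)\le(M-m+1)r^{14},\qquad\mu_U(H_s)\ge k^{-7},\qquad\mu_U(E)\le\epsilon_m.
\]
Then $H_s\setminus E$ has a flat subset of size $r^m$.
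\end{prop}

\begin{proof}
For $m=0$, the set $H_s\setminus E$ is nonempty because $\epsilon_0<k^{-7}$, and a single point is flat. Now let $m\ge1$, assume that the proposition holds for $m-1$, and suppose that $H_s\setminus E$ has no flat subset of size $r^m$. Write $\epsilon=\epsilon_{m-1}$, so that $\epsilon\le k^{-1000}$ and $\epsilon^{1000}=\epsilon_m\ge e^{-r}$. Every cell below has complexity at most $\cx(U)+r^{14}\le r^{15}$. It therefore meets the complexity requirements of both Lemma \ref{lem:dense} and the inductive hypothesis.

To keep track of $H_s$ and $E$ as we move between cells, we define
\[
\Phi(W)=\mu_W(H_s)-\epsilon^{-999}\mu_W(E).
\]
Note that $\Phi\le1$, that $\Phi(U)\ge k^{-7}-\epsilon$, and that $\mu_W(E)\le\epsilon^{999}$ whenever $\Phi(W)\ge0$.

\begin{claim}\label{claim:select}
Let $W$ be a cell with $\Phi(W)\ge\epsilon$, and let $C$ be a regular Bohr set consisting of small shifts for $W$. If $R\subseteq W$ and $\mu_W(R)\le3\epsilon^2$, then there exists $x\in W\setminus R$ with $\Phi(x+C)\ge\Phi(W)-4\epsilon^2$.
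\end{claim}

\begin{proof}
By \eqref{eq:shift}, $\E_{x\in W}\Phi(x+C)\ge\Phi(W)-2\epsilon^{-999}\eta\ge\Phi(W)-\epsilon^2$. The points of $R$ contribute at most $3\epsilon^2$ to this average. The other points thus contribute at least $\Phi(W)-4\epsilon^2$, which is positive, and the claim follows.
\end{proof}

The next claim is the greedy procedure. It turns a weak bound on the density of $H_{t+1}$ into a much stronger bound on the density of the larger set $H_t$.

\begin{claim}\label{claim:greedy}
Let $t\ge s$, and let $U'$ be a cell with $\cx(U')\le\cx(U)+2r^{13}$, $\Phi(U')\ge2\epsilon$ and $\mu_{U'}(H_{t+1})\le\epsilon^{10}$. Then there is a cell $U''$ with
\[
\cx(U'')\le\cx(U')+2r^{12},\qquad\Phi(U'')\ge\Phi(U')-\epsilon,\qquad\mu_{U''}(H_t)\le\epsilon^{100}.
\]
\end{claim}

\begin{proof}
For a cell $V$ and $y\in\Z_p$, let
\[
g_V(y)=\PP_{x\in V}\left[(x+y)/2\in H_{t+1}\right].
\]
By \eqref{eq:shift}, $|g_V(y+w)-g_V(y)|\le\eta$ for all $w\in B_V^-$. Also, $\E_{y\in W}\,g_V(y)=\E_{y\in V}\,g_W(y)$ for any two cells $V$ and $W$.

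\vspace{0.1cm}
\noindent\textbf{Step 1.} We first find a cell with few midpoints in $H_{t+1}$. Let $B=B_{U'}^-$, and consider $W=x+2\cdot B$ for $x\in U'$. The midpoint of two random elements of $W$ is $x+u+u'$, where $u,u'\in B$ are random. By \eqref{eq:shift}, the average of $\E_{y\in W}\,g_W(y)$ over $x\in U'$ is at most $2\epsilon^{10}$. So this quantity exceeds $\epsilon^8$ for at most a $2\epsilon^2$ fraction of the $x\in U'$. By Claim \ref{claim:select}, we can fix $W$ with
\[
\E_{y\in W}\,g_W(y)\le\epsilon^8\qquad\text{and}\qquad\Phi(W)\ge\Phi(U')-4\epsilon^2\ge\epsilon.
\]

\vspace{0.1cm}
\noindent\textbf{Step 2.} Starting from $V_0=W$, we choose cells $V_1,V_2,\dots$ one at a time. Put $\theta_0=\epsilon^6$ and $\theta_i=\epsilon^2$ for $i\ge1$. The set of points excluded by $V_0,\dots,V_b$ is
\[
F_b=\{y\in\Z_p:g_{V_i}(y)>\theta_i\text{ for some }0\le i\le b\}.
\]
For each $i\ge1$, we require that $B_{V_i}\subseteq B_{V_{i-1}}^-$, that $\cx(V_i)\le\cx(V_{i-1})+3r^2+r^{11}$, and that
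\begin{equation}\label{eq:pieces}
\mu_{V_i}(H_t)\ge k^{-7},\qquad\mu_{V_i}(E\cup F_{i-1})\le\epsilon^6.
\end{equation}

Suppose that $V_0,\dots,V_b$ have been chosen, where $0\le b<r$. For $1\le i\le b$, we have
\[
\E_{y\in W}\,g_{V_i}(y)=\E_{y\in V_i}\,g_W(y)\le\theta_0+\mu_{V_i}(F_0)\le2\epsilon^6.
\]
The Bohr set $C=B_{V_b}^-$ is contained in $B_{V_i}^-$ for all $0\le i\le b$. Hence, if $y+C$ meets $F_b$, then $g_{V_i}(y)>\theta_i-\eta\ge\theta_i/2$ for some $i\le b$. By Markov's inequality, the fraction of $y\in W$ for which this happens is at most $2\epsilon^2+4r\epsilon^4\le3\epsilon^2$. Claim \ref{claim:select} now gives a cell $U''=y+C$ which is disjoint from $F_b$ and satisfies
\[
\Phi(U'')\ge\Phi(U')-8\epsilon^2\ge\Phi(U')-\epsilon>0.
\]
Its complexity is at most $\cx(U')+6r^2+b(3r^2+r^{11})\le\cx(U')+2r^{12}$.

If $\mu_{U''}(H_t)\le\epsilon^{100}$, the procedure stops and the claim holds. Otherwise, note that $\mu_{U''}(E\cup F_b)=\mu_{U''}(E)\le\epsilon^{999}$. We apply Lemma \ref{lem:dense} on $U''$ to the set $H_t$, with $\beta=\epsilon^{100}$ and exceptional set $E\cup F_b$. Since $k^8\epsilon^{-900}\epsilon^{999}\le\epsilon^6$, the resulting cell meets all the requirements for $V_{b+1}$.

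\vspace{0.1cm}
\noindent\textbf{Step 3.} It remains to show that the procedure cannot produce $V_1,\dots,V_r$. Suppose that it does. Working in the order $b=r,r-1,\dots,1$, we choose flat sets $X_b\subseteq H_t\setminus(E\cup F_{b-1})$ of size $r^{m-1}$.

When we come to $X_b$, the set $X=X_{b+1}\cup\dots\cup X_r$ has fewer than $k$ elements and is disjoint from $F_b$. In particular, $g_{V_b}(y)\le\epsilon^2$ for every $y\in X$. Let
\[
E_b=E\cup F_{b-1}\cup X\cup\{x:(x+y)/2\in H_{t+1}\text{ for some }y\in X\}.
\]
By \eqref{eq:size} and \eqref{eq:pieces},
\[
\mu_{V_b}(E_b)\le\epsilon^6+k/\sqrt p+k\epsilon^2\le\epsilon.
\]
The inductive hypothesis, applied to the cell $V_b$, gives a flat set $X_b\subseteq H_t\setminus E_b$ of size $r^{m-1}$.

The sets $X_1,\dots,X_r$ are pairwise disjoint. If $x$ and $y$ lie in different ones, then $h((x+y)/2)\le t\le h(x)$. Their union is therefore a flat subset of $H_s\setminus E$ of size $r^m$, contrary to our assumption.
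\end{proof}

We now apply Claim \ref{claim:greedy} repeatedly, at decreasing heights. We construct cells $U_0,\dots,U_r$ and integers $t_0>t_1>\dots>t_r\ge s$ such that
\begin{equation}\label{eq:rounds}
\cx(U_i)\le\cx(U)+2ir^{12},\qquad\Phi(U_i)\ge k^{-7}-(i+1)\epsilon,\qquad\mu_{U_i}(H_{t_i})\le\epsilon^{100}.
\end{equation}
To begin, take $U_0=U$ and $t_0=1+\max h$.

Suppose that $U_i$ and $t_i$ have been found, where $i<r$. By \eqref{eq:rounds}, $\mu_{U_i}(H_s)\ge\Phi(U_i)\ge2\epsilon$. Let $t_{i+1}$ be the largest integer $t$ with $\mu_{U_i}(H_t)\ge\epsilon^{10}$. Then $s\le t_{i+1}<t_i$, and Claim \ref{claim:greedy} with $U'=U_i$ and $t=t_{i+1}$ gives a cell $U_{i+1}$ satisfying \eqref{eq:rounds}.

Each round also supplies a flat set. For $0\le i<r$, we have $\mu_{U_i}(H_{t_{i+1}})\ge\epsilon^{10}$ and $\mu_{U_i}(E\cup H_{t_i})\le2\epsilon^{100}$. By Lemma \ref{lem:dense}, there is a cell $V$ with $\cx(V)\le\cx(U_i)+r^{11}$ and
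\[
\mu_V(H_{t_{i+1}})\ge k^{-7},\qquad\mu_V(E\cup H_{t_i})\le2k^8\epsilon^{10}\le\epsilon.
\]
By the inductive hypothesis, there is a flat set $Y_i\subseteq H_{t_{i+1}}\setminus(E\cup H_{t_i})$ of size $r^{m-1}$. The heights of the points of $Y_i$ lie in $[t_{i+1},t_i)$, and these intervals are pairwise disjoint. Hence $Y_0\cup\dots\cup Y_{r-1}$ is a flat subset of $H_s\setminus E$ of size $r^m$. This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Choose $c\le1/50$ small enough that $k\ge(\log p)^{c\log\log p}$ for all large $p$. The group $\Z_p=\Bohr(\{0\},1)$ is a cell of complexity $1$, and $H_0$ has density at least $e^{-r}$ on it. Lemma \ref{lem:dense} with $E=\emptyset$ gives a cell $U$ with $\cx(U)\le r^{14}$ and $\mu_U(H_0)\ge k^{-7}$. Proposition \ref{prop:induction} with $m=M$, $s=0$ and $E=\emptyset$ then gives a flat subset of $H_0$ of size $r^M=k$, contrary to the assumption made at the start of the section.
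\end{proof}

\section{Sum-avoiding subsets of the integers}\label{sec:integers}

We can now prove our main result, restated here.

\mainthm*

As in \cite{SSV}, we find additive structure in $A$ by combining Tur\'an's theorem with the Balog--Szemer\'edi--Gowers theorem and a Freiman-type theorem. We record the result of the last two steps in the form that we need.

\begin{lem}\label{lem:progression}
There exists $C>0$ such that the following holds for all $K\ge2$. Let $Y$ be a finite nonempty set of integers in which $y_1+y_2=y_3+y_4$ has at least $|Y|^3/K$ solutions. Then there is an arithmetic progression $P$ with
\[
\log|P|\ge\frac{\log|Y|-C(\log K)^7}{C(\log K)^6}\qquad\text{and}\qquad\mu_P(Y)\ge K^{-C}.
\]
\end{lem}

\begin{proof}
By the Balog--Szemer\'edi--Gowers theorem \cite{BS,Gow}, there is $Y'\subseteq Y$ with $|Y'|\ge K^{-O(1)}|Y|$ and $|Y'+Y'|\le K^{O(1)}|Y'|$. For a set with this doubling, a theorem of Sanders \cite[Theorem 1.1]{San12} says that $2Y'-2Y'$ contains a proper generalized arithmetic progression of dimension $O((\log K)^6)$ and size at least $\exp(-O((\log K)^7))|Y'|$. Its longest side gives an arithmetic progression $P_0\subseteq2Y'-2Y'$ of the required length.

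By the Pl\"unnecke--Ruzsa inequality (see \cite{TV}), $|Y'-P_0|\le|3Y'-2Y'|\le K^{O(1)}|Y'|$. Since $\sum_{x\in Y'-P_0}|Y'\cap(x+P_0)|=|Y'||P_0|$, some translate $P$ of $P_0$ has $\mu_P(Y')\ge K^{-O(1)}$.
\end{proof}

For a set $A$ of positive integers, let $A_j=A\cap[2^j,2^{j+1})$ be its $j$th \emph{layer}. The next lemma bounds the number of heights that can occur.

\begin{lem}\label{lem:layers}
Let $A$ be a set of at most $n$ positive integers with no sum-avoiding subset of size $K$. Then $A$ has at most $6K(1+\log_2n)^2$ nonempty layers.
\end{lem}

\begin{proof}
Call a nonempty layer $A_j$ \emph{slow} if $|A_{j+1}|\le2|A_j|$. Moving upwards from any nonempty layer, we reach a slow layer within $\log_2n$ steps. It is thus enough to show that, for each power of two $q\le n$, the number $\ell$ of slow layers with size in $[q,2q)$ is at most $6K$.

Consider the graph on the union of these layers in which two distinct elements are adjacent if their sum is in $A$. If $b\in A_j$ is adjacent to $a<b$, then $a+b\in A_j\cup A_{j+1}$. So every vertex has fewer than $6q$ smaller neighbors, and we can color the graph greedily with $6q$ colors. The graph has at least $\ell q$ vertices and each color class is sum-avoiding, so $\ell/6<K$.
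\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K\ge2$ be the least integer such that $A$ has no sum-avoiding subset of size $K$. We may assume that $K\le\exp((\log\log n)^2)$. Replace $A$ by the set of positive elements of $A$ or of $-A$, whichever is larger. The new set has at least $(n-1)/2$ elements, and it still has no sum-avoiding subset of size $K$.

By Lemma \ref{lem:layers}, there are at most $L=6K(1+\log_2n)^2$ nonempty layers. A largest layer $Y=A_{j_0}$ therefore has size $n^{1-o(1)}$. By Tur\'an's theorem, at least $|Y|^2/K-|Y|\ge|Y|^2/(2K)$ ordered pairs of elements of $Y$ have their sum in $A$. These sums lie in $A_{j_0+1}$, which has at most $|Y|$ elements. By the Cauchy--Schwarz inequality, $y_1+y_2=y_3+y_4$ has at least $|Y|^3/(4K^2)$ solutions in $Y$. Lemma \ref{lem:progression} now gives a progression $P=\{u+vi:1\le i\le N\}$ with $v\ne0$, $\log N\ge(\log n)^{1/2}$ and $\mu_P(Y)\ge K^{-O(1)}$.

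Choose a prime $p\in(N,2N]$, and regard $\{1,\dots,N\}$ as a subset of $\Z_p$. For $1\le i\le N$, let $h(i)$ be the largest $j\ge0$ such that
\[
2^j(u+vi)\in A_{j_0+j},
\]
if there is such a $j$. Set $h=-1$ at all other points of $\Z_p$. The set $\{x:h(x)\ge0\}$ has density at least $K^{-O(1)}\ge\exp(-O((\log\log p)^2))$. By Theorem \ref{thm:flat}, it has a flat subset $X$ with
\[
\log|X|=\Omega((\log\log p)^2)=\Omega((\log\log n)^2).
\]

Suppose that $|X|\ge2KL$. The function $h$ takes at most $L$ nonnegative values, so $X$ contains $K$ integers $i\in\{1,\dots,N\}$ of the same parity and the same height $j$. The corresponding elements $2^j(u+vi)$ of $A_{j_0+j}$ do not form a sum-avoiding set. Hence, for two of these integers $i\ne i'$,
\[
2^{j+1}\left(u+v\,\frac{i+i'}{2}\right)=2^j(u+vi)+2^j(u+vi')\in A_{j_0+j+1}.
\]
Here $(i+i')/2$ is an integer in $\{1,\dots,N\}$, and it is also the midpoint of $i$ and $i'$ in $\Z_p$. Its height is at least $j+1$, which is impossible since $X$ is flat. Thus $|X|<12K^2(1+\log_2n)^2$, and so $\log K=\Omega((\log\log n)^2)$. As $A$ has a sum-avoiding subset of size $K-1$ before the replacement above, the theorem follows.
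\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem \ref{thm:main} and Ruzsa's construction together give
\[
\exp\left(\Omega((\log\log n)^2)\right)\le\phi(n)\le\exp\left(O(\sqrt{\log n})\right),
\]
and it remains open which bound is closer to the truth.

\begin{ques}\label{ques:phi}
Is there $c>0$ such that $\phi(n)\ge\exp((\log n)^c)$ for all sufficiently large $n$?
\end{ques}

The arguments of Sections \ref{sec:cells} and \ref{sec:integers} are efficient enough for a bound of this shape. The loss occurs in Proposition \ref{prop:induction}. Each level of the induction gains a factor of $r$, but raises the permitted density of the exceptional set to a fixed power, so we can afford only $O(\log r)$ levels. By the argument of Section \ref{sec:integers}, a positive answer to the next question would give a positive answer to Question \ref{ques:phi}.

\begin{ques}
Does Theorem \ref{thm:flat} hold with a flat subset of size $\exp((\log p)^c)$?
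\end{ques}

\end{document}
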